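# Optimal Non-Clairvoyant Weighted Flow Time Scheduling via Bounded Borrowing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider online preemptive scheduling on a single machine with the goal of minimizing the total weighted flow time. The scheduler is *non-clairvoyant*: it sees the weight of a job on arrival, but learns the processing time only by finishing the job. For unit weights, the optimal randomized competitive ratio on $n$ jobs has long been known to be $\Theta(\log n)$ (SODA'93, JACM'04). For arbitrary weights, the published polylogarithmic guarantees need information on processing times or a faster machine.

We determine the optimal ratio for arbitrary weights by giving a randomized $\mathcal O(\log n)$-competitive algorithm. It runs at unit speed and knows neither $n$ nor the range of the weights. Our analysis, like that of Lindermayr and Schlöter, measures borrowed work at bottlenecks. We design the algorithm so that its bottlenecks have small capacity.

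## 1 Introduction

Jobs with weights $w_j$ and processing times $p_j$ are released over time and must be processed on one machine, with preemption. A job released at $r_j$ and completed at $C_j$ has *flow time* $C_j-r_j$, and we want to minimize $\sum_j w_j(C_j-r_j)$. A *non-clairvoyant* algorithm learns $w_j$ at time $r_j$ and $p_j$ at time $C_j$. A randomized algorithm is *$\rho$-competitive* if, on every instance fixed in advance, its expected cost is at most $\rho$ times the offline optimum.

For unit weights, the problem is well understood. Motwani, Phillips, and Torng [MPT94] proved lower bounds of $\Omega(n^{1/3})$ for deterministic and $\Omega(\log n)$ for randomized algorithms. Kalyanasundaram and Pruhs [KP03] achieved $\mathcal O(\log n\log\log n)$ with Randomized Multi-Level Feedback (RMLF), and Becchetti and Leonardi [BL04] obtained the tight bound $\mathcal O(\log n)$.

Running RMLF and ignoring the weights gives only $\mathcal O(W\log n)$, where $W$ is the ratio of the largest to the smallest weight. The better published guarantees give the algorithm additional power:

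- **Clairvoyance:** With known processing times, the ratio $\mathcal O(\log W)$ is achievable [BD07], as are ratios logarithmic in the range of processing times or densities [AT18].
- **Speed augmentation:** At speed $1+\varepsilon$, a weighted version of Shortest-Elapsed-Time-First (SETF) is $\mathcal O(1/\varepsilon)$-competitive [BD07].
- **Predictions:** With estimates of distortion $\mu$, the ratio $\mathcal O(\mu^2\log W)$ is achievable [ALT21].

Thus weights and unknown processing times each cost a logarithmic factor in the known algorithms. We show that facing both together is, up to a constant factor, no harder than facing unknown processing times alone.

### 1.1 Our Results

As in the original RMLF, we assume that some positive lower bound on processing times, such as a clock tick, is known. We scale time so that $p_j\ge1$. The guarantee does not depend on how crude this bound is.

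**Theorem 1.1.** *There is a randomized non-clairvoyant $\mathcal O(\log n)$-competitive algorithm for total weighted flow time on a single machine. It does not need to know $n$.*

This matches the lower bound of [MPT94]. Appendix C recalls that bound in our normalization.

**Corollary 1.2.** *The optimal randomized non-clairvoyant competitive ratio for total weighted flow time on a single machine is $\Theta(\log n)$.*

We use terminology from the work of Lindermayr and Schlöter [LS26] on unweighted scheduling with delayed clairvoyance. Following [KP00], they say that a job can *borrow* from the jobs that run during its lifetime. Their algorithm sometimes departs from SETF, and then a borrower can no longer be compared with its lender. They repair this by showing that such borrowing passes through *bottleneck* jobs, whose capacity they bound.

Weights also force us to depart from SETF, and we too bound the capacity of bottlenecks. Here the bottlenecks are sets of jobs that may already outweigh the optimum's backlog by a factor of $\log n$. With the quanta of RMLF, the natural bound on their capacity loses a second factor of $\log n$. We avoid this loss with a new rule for random quanta.

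### 1.2 Further Related Work

Constant ratios for weighted flow time are impossible even with clairvoyance, both deterministically [BC09] and with randomization [Lin26]. On two or more machines, the ratio is polynomial [CKZ01]. For unit weights, the deterministic non-clairvoyant ratio was recently shown to be $\Theta(n^{\sqrt2-1})$, and there knowing $n$ provably helps [BELS26]. Partial information on processing times allows constant ratios for unit weights [GKLSY25, GKLSY26].

We reuse several known ideas:

- Random promotion thresholds, and one volume argument per queue, come from [KP03, BL04].
- Preferring a job that outweighs the denser jobs goes back to [CKZ01].
- Keeping unstarted jobs as witnesses for started ones appears in [BLMP04, ALT21, GKLSY26].
- Discarding polynomially small time scales is in the spirit of [LR07].
- Our quanta are analyzed using Nevzorov's independence of record indicators [Nev85].

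### 1.3 Organization

Section 2 presents the algorithm, and Section 3 gives the main line of the analysis. Appendices A and B contain the probabilistic and counting arguments. We do not optimize constants.

## 2 The Algorithm

Logarithms are binary, and jobs are numbered in order of release. We write $A(t)$ for the set of released and unfinished (*alive*) jobs, and $w(S)$ for the total weight of a set $S$. Losing a factor of 2, we round all weights to powers of two.

The *block length* $\kappa_j$ of job $j$ is the least power of four that is at least $256\log(2j)$. The analysis also uses $K:=\kappa_n=\mathcal O(\log n)$. A *group* $g$ consists of all jobs with the same weight $w_g$ and block length $\kappa_g$. It is *closed* once a job with a larger block length has been released, and *open* before. Geometric sums give, for all $V,k>0$,
$$\sum_{g:\,w_g\kappa_g\le V,\ \kappa_g\ge k}w_g\le \frac{4V}{k},\qquad \sum_{g:\,w_g\kappa_g\le V}w_g\Big(\sqrt{\kappa_g}+\log^2\frac V{w_g}\Big)=\mathcal O(V).\tag{1}$$

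Each job moves through consecutive *stages* $h\in\mathbb Z$. In stage $h$, its *unit* is $2^h$ and its *rank* is $\theta_j:=2^h/w_j$. Ranks are always powers of two. Job $j$ begins at rank $1/\max_{j'\le j}w_{j'}$. So its first unit is at most 1, and it begins at no higher rank than any older job.

In each stage a job is given one *quantum* of processing. If this does not finish it, the job is *promoted* to the next stage. A job is *fresh* until it starts its current quantum, and *started* afterwards. It is *solid* in stage $h$ if it enters that stage with remaining time at least $2^{h-1}$. Every job is solid in its first stage. The *queue* $(g,h)$ consists of the alive jobs of group $g$ in stage $h$.

**Intuition.** Running the job of lowest rank imitates weighted SETF. This rule can starve a heavy job that is nearly finished. We therefore keep *reserves* of light jobs, which wait as long as heavier work exists. The reserves will be our bottlenecks.

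To make most waiting jobs solid, a quantum must sometimes be $\kappa$ units long. But a reserve should be able to lend only $\mathcal O(1)$ units per job. We achieve both by letting $\kappa$ consecutive jobs share a noisy budget of $\mathcal O(\kappa)$ units.

Three more devices deal with not knowing $n$. *Marks* make a job count as heavier while its rank is far below the ranks already seen. *Parking* keeps a fresh job behind the started ones. *Retirement* shrinks the budgets of old groups.

**Algorithm Description: Quanta.** Fix a group with block length $\kappa$ and a stage, and measure processing in the unit of that stage. Cut the jobs that enter the stage, in order of release, into *blocks* of $\kappa$ jobs. For each block, draw independent Gumbel variables $G_0,\dots,G_\kappa$, so that $\Pr[G_l\le x]=\exp(-e^{-x})$.

The block is *wild* if $\sum_l|G_l|>7\kappa$. In a wild block every job has *nominal quantum* 1. Otherwise, let $m_l$ be the remaining time of the $l$th job on entering the stage, and set
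$$\beta_1=\kappa+G_0,\qquad q_l=\beta_l-G_l,\qquad \beta_{l+1}=\beta_l-\min\{m_l,q_l\}+4.$$
The nominal quantum of the $l$th job is $\max\{q_l,1\}$. Once that quantum is over, the algorithm knows $\min\{m_l,q_l\}$.

For each job and stage, we also place a *grid* on the job's elapsed time, with a spacing of one unit and an independent uniform offset. The actual quantum extends the nominal one to the next grid point.

A group *retires* as soon as it is closed and has fewer than $\kappa$ alive jobs. Each of its quanta in progress is then *shortened*: it ends at the next grid point at which the job has received at least one unit in this stage. Quanta that start later use new blocks and new Gumbel variables, with $\sqrt\kappa$ in place of $\kappa$. Everywhere else, $\kappa_j$ keeps its original value.

**Algorithm Description: Selection.** Let $b$ and $\Gamma$ be large constants, fixed in Section 3.5. For every $c\in\mathbb Z$ we keep a *mark* $H_c$, initially 0. The *class* of an alive job $j$ is the least $c$ such that
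$$w_j\kappa_j\le b^c\qquad\text{and}\qquad \theta_j\ge H_c\,2^{-b^c/w_j}.\tag{2}$$
A job is *$c$-light* if its class is at most $c$, and *$c$-heavy* otherwise. All jobs of a queue have the same class.

Order the alive jobs by increasing rank, with older jobs first in case of ties. The *reserve* $B_c$ contains each $c$-light job for which the $c$-light jobs after it weigh less than $\Gamma b^c$. Thus $w(B_c)\le(\Gamma+1)b^c$. We assign *levels* by going through $c$ in increasing order:

1. The last fresh $c$-light job without a level, if there is one, is *parked for $c$* and gets level $c-\frac12$.
2. All jobs of $B_c$ without a level get level $c$.

An *event* is a release, a completion, or the end of a quantum. At every event, **choose the first job among those of maximum level**, and run it until the next event. If the chosen job $j$ is fresh, it starts its quantum, and we set
$$H_c\leftarrow\max\{H_c,\ \theta_j(w_j/b^c)^2\}\qquad\text{for all }c\ge\operatorname{class}(j).$$
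In particular, at all times,
$$H_c\ge b^{-2(c-m)}H_m\qquad\text{for }m\le c.\tag{3}$$

**Properties.** The algorithm never idles while a job is alive. It has the following structure.

**Lemma 2.1.**

*(a) When a job starts a quantum, all jobs before it have a smaller class.*

*(b) The class of a job is constant within a stage and never increases.*

*(c) Only the first job of a group can start a quantum. The jobs of a group pass through each stage in order of release.*

*Proof.* (a) Let $j$ start, and suppose an earlier job $j'$ has at least its class. Then $j'$ has a smaller level than $j$, equal to $c$ or $c-\frac12$ for some $c\ge\operatorname{class}(j)$. In the first case, $j\in B_c$. In the second, $j'$ was parked although $j$ was a later candidate. Both are contradictions.

(b) Marks only grow, so a class can decrease only by promotion. When $j$ starts, a mark $H_c$ changes only if $c\ge\operatorname{class}(j)$, and its new value is at most $\theta_j$. By (a), all jobs of class $c$ have rank at least $\theta_j$, so they still satisfy (2).

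(c) Within a group, earlier jobs have no smaller class, so (a) gives the first claim. A promoted job is therefore the oldest of its queue. By induction and the choice of initial ranks, no job is ever in a higher stage than an older alive job of its group. ∎

**Lemma 2.2.**

*(a) Suppose the $c$-light jobs after some position in the order weigh at least $\Gamma b^c$. This remains true as long as all chosen jobs have level greater than $c$.*

*(b) As long as all chosen jobs have level at least $c$, a job parked for $c$ stays parked for $c$ or is replaced by a later job.*

*Proof.* (a) Jobs stay $c$-light and only move later. If a $c$-light job completes, it was outside $B_c$, so weight at least $\Gamma b^c$ remains after it.

(b) The parked job is not chosen, so it stays fresh. Consider any $c'<c$ for which it is $c'$-light. It stays outside $B_{c'}$ by (a). A later job is parked for $c'$, and this persists by induction on $c$. So it remains a candidate for being parked for $c$. ∎

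**Lemma 2.3.**

*(a) By the end of stage $h$, job $j$ has received at most $54\kappa_j2^h$ processing.*

*(b) If a group $g$ has $x$ alive jobs, these receive $\mathcal O(x+\kappa_g)2^h$ further processing in stage $h$. If $g$ is closed, the bound is $\mathcal O(x+\sqrt{\kappa_g})2^h$.*

*Proof.* We show that a block receives at most $27\kappa$ units, which gives (a). This is clear for wild blocks. Otherwise, job $l$ receives at most $\min\{m_l,q_l\}+(1-q_l)^++1$. We always have $\beta_l\ge G_{l-1}+4$. So the first terms telescope to at most $12\kappa$. Also $(1-q_l)^+\le|G_{l-1}|+|G_l|$, and these terms sum to at most $14\kappa$.

By Lemma 2.1(c), the jobs in (b) meet at most $x/\kappa_g+2$ blocks of stage $h$. After retirement the same holds with $\sqrt{\kappa_g}$, and a shortened quantum lasts at most two more units. A closed group that has not retired has $x\ge\kappa_g$. ∎

## 3 Overview of the Analysis

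Fix an optimal schedule, and let $O(t)$ be its set of alive jobs at time $t$. Then $\mathrm{OPT}=\int w(O(t))\,dt\ge\Lambda:=\sum_jw_jp_j$. We only consider times $t$ at which no event occurs and $A(t)\neq\emptyset$. At such times $O(t)\ne\emptyset$, since the algorithm does not idle. We prove the following local statement.

**Theorem 3.1.** *For every $t$ there is a random set of integers, called fine at $t$, with the following properties.*

*(i) Fix $a$ consecutive integers. The probability that none is fine at $t$ is at most $2(4b)^{-a}$. The probability that this happens for at least one $t$ is at most $4n(4b)^{-a}$.*

*(ii) Let $i$ be fine at $t$ with $b^i\ge K\,w(O(t))$. If the job running at $t$ was chosen with level greater than $i$, then its elapsed or its remaining time is at most $4\Gamma\,2^{-K}\Lambda/b^i$.*

*Proof of Theorem 1.1.* Let $i(t)$ be the least fine integer with $b^{i(t)}\ge K\,w(O(t))$. By (i), $\mathbb E[b^{i(t)}]=\mathcal O(K\,w(O(t)))$. If the running job was chosen with level at most $i(t)$, then
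$$w(A(t))\le\sum_{c\le i(t)}(\Gamma+2)b^c=\mathcal O(b^{i(t)}).$$
These times cost $\mathcal O(K)\cdot\mathrm{OPT}$ in expectation.

For each weight $w$ of the instance, let $i_w(t)$ be the largest fine $i$ with $b^i<w$, and put $i_w=\min_ti_w(t)$. By (i), $\mathbb E[w/b^{i_w}]=\mathcal O(n)$.

Now take any other time $t$, and let $w$ be the largest alive weight. The level of the running job exceeds both $i(t)$ and $i_w(t)$. Applying (ii) to the larger of the two shows that this job is within $4\Gamma2^{-K}\Lambda/b^{i_w}$ of its beginning or its end. For fixed $w$, such times have measure at most $2n$ times this amount, and $w(A(t))\le nw$. Summing over the at most $n$ weights, their expected cost is $\mathcal O(n^42^{-K}\Lambda)=\mathcal O(\mathrm{OPT})$. ∎

It remains to prove Theorem 3.1. From now on, fix $t$ and write $O=O(t)$. Marks refer to time $t$ unless stated otherwise. Constants in $\mathcal O(\cdot)$ are now absolute: they do not depend on $b$, on $\Gamma$, or on the constant $\nu$ introduced later.

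### 3.1 Borrowing

Fix an integer $i$. In Sections 3.1–3.3, *light* means $i$-light. We say that $i$ is *saturated at $\theta$* if the light jobs of rank at least $\theta$ in $A(t)$ weigh at least $\Gamma b^i$.

A *phase* is an interval between consecutive events, and the last phase is cut off at $t$. Levels and reserves in a phase are those used for the decision at its beginning. We may assume that time begins with an idle phase.

**Definition 3.2 (Cut).** For a rank $\theta$, the *$\theta$-phase* is the last phase in which the machine is idle, or the chosen job has level less than $i$, or the chosen job is light and has rank greater than $\theta$. Let $s_\theta$ be its end. Jobs released in $[s_\theta,t)$ are *new for $\theta$*, and jobs alive in the $\theta$-phase are *old for $\theta$*. Let $L(\theta)$ be the processing given during $[s_\theta,t]$ to jobs that are old or belong to $O$.

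Note that $s_\theta$ is non-increasing in $\theta$. In the language of [LS26], $L(\theta)$ bounds what the new jobs outside $O$ can borrow from all other jobs. Only this cut condition is needed, and no flow has to be constructed.

**Lemma 3.3.**

*(a) The jobs outside $O$ that are new for $\theta$ have total remaining time at most $L(\theta)$ at time $t$.*

*(b) If $i$ is not saturated at $2\theta$, then all old jobs are light. An old job that runs after $s_\theta$, or has rank at most $\theta$ at time $t$, had rank at most $\theta$ and level less than $i$ in the $\theta$-phase.*

*Proof.* (a) The optimum processes these jobs entirely within $[s_\theta,t]$, and the algorithm is busy throughout this interval.

(b) Suppose the job chosen in the $\theta$-phase has level greater than $i$. Then it is light, has rank greater than $\theta$, and is outside $B_i$. The light jobs after it weigh at least $\Gamma b^i$ and do not run in $[s_\theta,t]$. So $i$ is saturated at $2\theta$, a contradiction.

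Hence all old jobs have level at most $i$ and are light. Those of rank greater than $\theta$ do not run again before $t$. Those of rank at most $\theta$ have level less than $i$ by the selection rule. ∎

### 3.2 The Capacity of the Bottlenecks

By Lemma 3.3, all borrowing from old jobs passes through the reserves $B_c$ with $c<i$ and the jobs parked for $c\le i$. We show that each of these bottlenecks lends at essentially one scale.

For a job $o\in O$, let $\rho_o$ be the rank at which it last ran before $t$, or 0 if it has not run. Let $D_i\ge1$ be a parameter with $D_i\,w(O)\le b^i$, and define
$$T_i=H_i2^{-D_i},\qquad \psi_i=\max\{\rho_o\kappa_o/D_i:\ o\in O,\ \kappa_o>D_i\},\qquad \varphi_i=\max\{T_i,\psi_i\},$$
where an empty maximum is 0. By (2), up to time $t$,
$$\text{a job }o\in O\text{ with }\kappa_o\le D_i\text{ is }i\text{-light whenever its rank is at least }T_i.\tag{4}$$

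**Lemma 3.4 (Bottleneck capacity).** *Let $\theta^*\ge\varphi_i$ be a rank such that $i$ is not saturated at $2\theta^*$. Then*

*(a) $\sum_{\theta\ge\theta^*}L(\theta)/\theta=\mathcal O(b^i+\Gamma b^{i-1})$, and*

*(b) the jobs of $A(t)$ that have a rank $\theta\ge\theta^*$ and are old for $\theta$ weigh $\mathcal O(b^i+\Gamma b^{i-1})$.*

*Proof.* **Jobs of $O$.** A job $o$ has received at most $54\kappa_ow_o\rho_o$ processing. If $\kappa_o>D_i$, this is at most $54D_iw_o\theta^*$. If $\kappa_o\le D_i$, then by (4) it contributes to $L(\theta)$ only for $\theta\ge\rho_o$. Either way, it adds at most $108D_iw_o$ to the sum in (a). The total is $\mathcal O(b^i)$.

Let $z$ be the job run in the last phase whose chosen level is less than $i$, if there is such a phase. It is light, so the same argument shows that it adds $\mathcal O(b^i)$ to (a). Its weight is at most $b^i$.

**One scale per bottleneck.** Fix a bottleneck: either the reserve $B_c$ with $c<i$, or the parking place for $c\le i$. Call $\theta\ge\theta^*$ *active* if the bottleneck holds a job of rank at most $\theta$ in the $\theta$-phase. Let $\theta_0$ be the least active rank.

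We claim that, for active $\theta$, no job held in the $\theta$-phase runs in $[s_\theta,t]$ at a rank greater than $\theta_0$. For a parking place we exclude $z$.

Such a run would occur no later than the $\theta_0$-phase, and all levels chosen after $s_\theta$ are at least $i$. For a reserve, the running job is outside $B_c$. By Lemma 2.2(a), $B_c$ then holds only ranks greater than $\theta_0$ in the $\theta_0$-phase, a contradiction. A parked job other than $z$ is still fresh at $s_\theta$. When it starts the quantum in question, a later job is parked for $c$, and Lemma 2.2(b) gives the same contradiction.

**Part (a).** By the claim, the job parked for $c$ contributes at most $54b^c\theta_0$ to $L(\theta)$. Summing over active $\theta$ and over $c\le i$ adds $\mathcal O(b^i)$.

For the other old jobs, assign each group to the level $c$ of its first unparked job in the $\theta$-phase. All its unparked jobs lie in $B_c$. The parked jobs of the groups assigned to $c$ weigh at most $(i-c+2)b^c$, since the job parked for $c'$ weighs at most $b^{\min\{c,c'\}}$.

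Apply Lemma 2.3(b) to these groups and to all ranks up to $\theta_0$. The open groups share one block length, so their terms $w_g\kappa_g$ sum to at most $2b^c$. For the closed groups, use (1). The contribution to $L(\theta)$ is thus $\mathcal O((\Gamma+i-c)b^c\theta_0)$. Summing over active $\theta$ and over $c<i$ adds $\mathcal O(\Gamma b^{i-1})$.

**Part (b).** For each bottleneck, the ranks $\theta_0$ and $2\theta_0$ contribute at most twice its maximum weight. By the claim, a job other than $z$ that is counted for $\theta>2\theta_0$ has had rank greater than $\theta_0$ since $s_\theta$. For a reserve, it therefore belongs to $B_c$ in the $\theta_0$-phase. For a parking place, it cannot exist, by Lemma 2.2(b). Summing over the bottlenecks proves (b). ∎

For large $b$ and $\Gamma$, part (a) gives $L(\theta^*)\le\Gamma b^i\theta^*$. Heavy jobs are new by Lemma 3.3(b), so Lemma 3.3(a) yields the following.

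**Corollary 3.5.** *If $i$ is not saturated at any rank $\theta\ge\varphi_i$, then the $i$-heavy jobs of $A(t)\setminus O$ have total remaining time at most $2\Gamma b^i\varphi_i$.*

### 3.3 Counting Jobs via Borrowed Work

Keep the assumptions of Lemma 3.4. A fresh solid job of rank $\theta$ has remaining time at least $w_j\theta/2$. So Lemmas 3.3 and 3.4 bound the weight of such jobs, and we must account for the others.

**Definition 3.6.** A light queue of rank $\theta\ge\theta^*$ at time $t$ is *irregular* if it contains a job that is new for $\theta$ and is started or not solid. Let $\mathcal Q$ be the set of irregular queues.

**Observation 3.7.** *An irregular queue that is $c$-light has rank $\theta\le2H_c(b^c/w_g)^2$.*

*Proof.* One of its jobs has started a quantum at rank $\theta$ or $\theta/2$. If it was $c$-light then, the update of $H_c$ gives the bound. Otherwise the second condition in (2) failed, so $\theta/2<H_c$. ∎

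Appendix A defines nonnegative random variables $U_{g,h}$, $X_g$, and $\xi_j$, which do not depend on $i$. Roughly, $U_{g,h}$ is the surplus of non-solid jobs in a queue, and $X_g$ measures how much these surpluses accumulate within a group. The variable $\xi_j$ guarantees that
$$\text{a fresh job }j\text{ has remaining time at least }w_j\theta_j\,2^{-1-2\kappa_j-\xi_j}.\tag{5}$$
The *mass* of a set of queues is the sum of $w_g(1+U_{g,h})$ over its members. Appendix B proves the next two lemmas.

**Lemma 3.8 (Counting).** *The light jobs of rank at least $\theta^*$ in $A(t)$ weigh*
$$\mathcal O\Big(b^i+\Gamma b^{i-1}+\operatorname{mass}(\mathcal Q)+\sum_{g:\,w_g\kappa_g\le b^i}w_gX_g\Big).$$

We call $\mathcal Q'\subseteq\mathcal Q$ a *window of size $V$* if there are $k\ge1$ and $\theta_0>0$ such that each queue in $\mathcal Q'$, with group $g$ and rank $\theta$, satisfies
$$w_g\max\{k,\kappa_g\}\le V\qquad\text{and}\qquad|\log(\theta/\theta_0)|\le k+2\log(V/w_g).$$
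For example, the irregular queues of class $c$ within $k$ consecutive ranks form a window of size $kb^c$.

**Lemma 3.9 (Windows).** *A window of size $V$ has mass at most $\mathcal O(V)+\sum_gw_gX_g$, where the sum is over the groups that occur in it.*

### 3.4 Good and Fine Levels

Define the *noise* at $c$ as
$$N_c=\xi_p+b^{-c}\sum_{g:\,w_g\kappa_g\le b^c}w_gX_g,$$
where $p$ is the job parked for $c$ in the state at time $t$. If there is none, omit $\xi_p$.

**Definition 3.10.** An integer $i$ is *good* if $\sum_{c\le i}b^{c-i}N_c\le\nu$, and *bad* otherwise. It is *fine* if, for every $m\le i$, at most a quarter of $m,\dots,i$ are bad.

Fine integers are good, and so are all sufficiently small integers. Appendix A.3 proves Theorem 3.1(i) when the constant $\nu$ is large enough in terms of $b$.

For part (ii), fix a fine $i_1$ with $b^{i_1}\ge K\,w(O)$. We choose the parameters of Section 3.2 downwards from $i_1$:
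$$D_{i_1}=K,\qquad D_{c-1}=\begin{cases}D_c/b^2&\text{if }c-1\text{ is good},\\ D_c\,b&\text{if }c-1\text{ is bad.}\end{cases}$$
Suppose $x$ of the integers $c,\dots,i_1-1$ are bad. Then $4x\le i_1-c+1$, so $3x\le i_1-c$. Hence $D_c=Kb^{3x-2(i_1-c)}\le Kb^{c-i_1}$. For $c\le i\le i_1$ we obtain
$$D_c\,w(O)\le b^c\qquad\text{and}\qquad D_i\le b^{2(i-c)}D_c.\tag{6}$$

### 3.5 Locating the Irregular Queues and the Proof of Theorem 3.1

We now cover the irregular queues by a few windows. This is where parking is used.

**Lemma 3.11.** *At time $t$, with at most one exception, every job of class $c$ is equal to or precedes a job $p$ that is parked for $c$. Moreover, every job $j$ of class $c$ with $\theta_j\le\theta_p/4$ satisfies $w_j\kappa_p\le b^c$.*

*Proof.* For fresh jobs, the first claim holds by definition. While a started job of class $c$ is present, all chosen levels are at least $c$. So at most one such job started its quantum with level $c-\frac12$. When any other one started, a later job was parked for $c$. This persists by Lemma 2.2(b).

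For the second claim, if $j$ is younger than $p$, then $\kappa_j\ge\kappa_p$ and (2) applies. Otherwise, $p$ began at a rank of at most $\theta_j$. It later started a quantum at rank $\theta_p/2$, while $j$ preceded it. By Lemma 2.1, $p$ was $c$-heavy then. As $w_p\kappa_p\le b^c$, this gives $\theta_p/2<H_c2^{-\kappa_p}$. Since $\theta_j\ge H_c2^{-b^c/w_j}$, we get $b^c/w_j>\kappa_p$. ∎

**Lemma 3.12.** *If $i\le i_1$ is good and $D_i\ge1$, then $i$ is not saturated at any rank $\theta\ge\varphi_i$.*

*Proof.* Only finitely many $i$ qualify, and we use induction on $i$. Suppose the claim fails, and let $\theta^*\ge\varphi_i$ be the largest saturated rank. Then Lemmas 3.4, 3.8, and 3.9 apply. Call an irregular queue of class $c$ and job weight $w$ *small* if $b^c/w\ge D_c/b^4$.

**Step 1: Small queues.** By Observation 3.7 and $\theta^*\ge T_i$, the irregular queues with $wD_i\le b^i$ form one window of size $b^i$, with $k=D_i$ and $\theta_0=H_i$.

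Any other small queue of class $c$ has $D_c/b^4\le b^c/w<D_i$. By (6), this leaves $\mathcal O((i-c+1)\log b)$ weights. For each of them, the irregular queues of class $c$ form a window of size $b^c$, with $k=b^c/w$ and $\theta_0=H_c$. This follows from (2) and Observation 3.7.

**Step 2: The other queues.** Fix a class $c$ that has an irregular queue that is not small. Then $D_c>b^4$. Let $m$ be the largest good integer below $c$, and put $a=c-m$. Then $D_m=b^{a-3}D_c\ge b^{a+1}$, so the induction hypothesis applies to $m$. Every queue under consideration satisfies
$$\kappa_g\le b^c/w<D_m/2.\tag{7}$$
We distinguish three cases by its rank $\theta$.

*Case (1): $\theta\le b^aT_m$.* By (3), $\theta\le H_cb^{3a}2^{-D_m}$. Then (2) gives $b^c/w\ge D_m-3a\log b\ge D_m/2$, contradicting (7).

*Case (2): $\theta\le b^a\psi_m$.* Let $o$ attain the maximum in $\psi_m$, so that $\kappa_o>D_m$. We claim that $\theta\ge\rho_o\kappa_o/D_i$.

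If $\kappa_o>D_i$, this follows from $\theta\ge\psi_i$. Otherwise it suffices to show $\theta\ge\rho_o$. If $\rho_o>\theta$, then by (4), $o$ ran as an $i$-light job at a rank greater than $\theta$. All jobs that are new for $\theta$ are then younger than $o$. So $\kappa_g\ge\kappa_o>D_m$, contradicting (7).

Thus $\psi_mD_m/D_i\le\theta\le b^a\psi_m$. By (6), the endpoints differ by a factor of at most $b^{3+2(i-c)}$. These queues form a window of size $\mathcal O((i-c+1)b^c\log b)$.

*Case (3): $\theta>b^a\varphi_m$.* Apply Lemma 3.11. The queue of the exceptional job and the queues of ranks $\theta_p/2$ and $\theta_p$ form two windows of size $\mathcal O(b^c)$. Suppose a further queue exists. Then $\kappa_p\le b^c/w<D_m$.

The job $p$ is outside $B_m$ and has rank greater than $\varphi_m$. If it were $m$-light, $m$ would be saturated at $\theta_p$. So $p$ is $m$-heavy, and (4) shows that $p\notin O$. Corollary 3.5 for $m$ and (5) now give
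$$w_p\theta_p\,2^{-1-2\kappa_p-\xi_p}\le2\Gamma b^m\varphi_m.$$
Put $d=b^m/w_p$ and $k=\max\{\kappa_p,d/b^a\}$. Then
$$\log\frac{\theta_p}{b^a\varphi_m}\le k\,(5+\log\Gamma+\xi_p).$$

Each further queue also satisfies $wk\le b^c$. If $k=\kappa_p$, this is Lemma 3.11. Otherwise $d>\kappa_pb^a$, and since $p$ is $m$-heavy, $\theta<\theta_p<H_m2^{-d}$. Then (2) and (3) give $b^c/w>d-2a\log b\ge k$. So the further queues form a window of size $(5+\log\Gamma+\xi_p)b^c$.

**Step 3: Summing up.** Each group occurs in $\mathcal O(1)$ windows per class. Since $i$ is good, Lemma 3.9 yields
$$\operatorname{mass}(\mathcal Q)=\mathcal O\Big(\sum_{c\le i}b^c\big((i-c+1)\log b+\log\Gamma+N_c\big)\Big)=\mathcal O\big(b^i(\log b+\log\Gamma+\nu)\big).$$
By Lemma 3.8, saturation at $\theta^*$ implies
$$\Gamma\le C\,(\Gamma/b+\log b+\log\Gamma+\nu)$$
for an absolute constant $C$. We first fix a sufficiently large $b\ge2C$, then $\nu$, and finally $\Gamma$ so large that this inequality is false. ∎

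*Proof of Theorem 3.1(ii).* Let $i=i_1$. As $D_i=K$, we have $\psi_i=0$. A job in stage $h$ has $p_j\ge2^{h-1}$, so $H_i\le2\Lambda/b^{2i}$ and $\varphi_i\le2^{1-K}\Lambda/b^{2i}$.

Suppose the running job was chosen with level greater than $i$. If it is $i$-light, then $i$ is saturated at its rank, so this rank is below $\varphi_i$ by Lemma 3.12. If it is $i$-heavy and belongs to $O$, its rank is below $\varphi_i$ by (4). In both cases, its elapsed time is at most $54b^i\varphi_i$. In the remaining case, Corollary 3.5 bounds its remaining time by $2\Gamma b^i\varphi_i$. ∎

## 4 Conclusion

For randomized non-clairvoyant algorithms on one machine, arbitrary weights change the optimal competitive ratio by only a constant factor. Bottlenecks served in [LS26] to analyze a given rule, and here similar ones are built into the rule. Our constants are large, and a simpler algorithm with the same guarantee would be welcome. It would also be interesting to find the best ratio for weighted flow time at speed $1+\varepsilon$.

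## References

- [ALT21] Y. Azar, S. Leonardi, N. Touitou. Flow time scheduling with uncertain processing time. STOC 2021.
- [AT18] Y. Azar, N. Touitou. Improved online algorithm for weighted flow time. FOCS 2018.
- [BC09] N. Bansal, H.-L. Chan. Weighted flow time does not admit O(1)-competitive algorithms. SODA 2009.
- [BD07] N. Bansal, K. Dhamdhere. Minimizing weighted flow time. ACM Trans. Algorithms, 2007.
- [BELS26] S. Bruchhold, F. Eberle, A. Lindermayr, M. Skutella. Deterministic nonclairvoyant flow-time scheduling. arXiv:2612.39076.
- [BL04] L. Becchetti, S. Leonardi. Nonclairvoyant scheduling to minimize the total flow time on single and parallel machines. J. ACM, 2004.
- [BLMP04] L. Becchetti, S. Leonardi, A. Marchetti-Spaccamela, K. Pruhs. Semi-clairvoyant scheduling. Theor. Comput. Sci., 2004.
- [CKZ01] C. Chekuri, S. Khanna, A. Zhu. Algorithms for minimizing weighted flow time. STOC 2001.
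- [GKLSY25] A. Gupta, H. Kaplan, A. Lindermayr, J. Schlöter, S. Yingchareonthawornchai. A little clairvoyance is all you need. FOCS 2025.
- [GKLSY26] A. Gupta, H. Kaplan, A. Lindermayr, J. Schlöter, S. Yingchareonthawornchai. Better late than never: Online flow time scheduling with online estimates. arXiv:2609.07402.
- [KP00] B. Kalyanasundaram, K. Pruhs. Speed is as powerful as clairvoyance. J. ACM, 2000.
- [KP03] B. Kalyanasundaram, K. Pruhs. Minimizing flow time nonclairvoyantly. J. ACM, 2003.
- [Lin26] A. Lindermayr. Weighted flow time does not admit constant-competitive randomized algorithms. arXiv:2611.30319.
- [LR07] S. Leonardi, D. Raz. Approximating total flow time on parallel machines. J. Comput. Syst. Sci., 2007.
- [LS26] A. Lindermayr, J. Schlöter. Delayed-clairvoyant flow time scheduling via a borrow graph analysis. arXiv:2602.21827.
- [MPT94] R. Motwani, S. Phillips, E. Torng. Non-clairvoyant scheduling. Theor. Comput. Sci., 1994.
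- [Nev85] V. B. Nevzorov. Record and interrecord times for sequences of nonidentically distributed random variables. Zap. Nauchn. Sem. LOMI 142, 1985.

## A The Random Quanta and the Proof of Theorem 3.1(i)

### A.1 A Single Stage

**Lemma A.1.** *There are absolute constants $C_0\ge1$ and $\gamma>0$ with the following property. Consider one stage with block length $\kappa\ge16$. Fix the grids and the remaining times of the first at most $2^\kappa$ jobs that enter it. For a suffix of this sequence, take the number of promoted jobs minus $C_0$ times the number of those that are solid in the next stage. Let $Z\ge0$ be the maximum over all suffixes, including the empty one. Then $\mathbb E e^{\gamma Z}=\mathcal O(1)$.*

*Proof.* **Records.** For the analysis, compute the values $q_l$ in all blocks, including the wild ones. Within a block, let
$$x_0=\kappa,\qquad x_l=m_1+\dots+m_l-4(l-1),\qquad M_l=\max_{0\le k\le l}(x_k+G_k).$$
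Since $\beta_{l+1}=\max\{\beta_l-m_l,G_l\}+4$, induction gives $m_l-q_l=x_l+G_l-M_{l-1}$. Call job $l$ a *record* if $m_l>q_l$.

The variables $e^{-x_l-G_l}$ are independent exponentials with rates $e^{x_l}$, and a record is a new minimum among them. By memorylessness, the minimum of independent exponentials is independent of their relative order. So the record events are independent (cf. [Nev85]), with probabilities $\pi_l=e^{x_l}/\sum_{k\le l}e^{x_k}$.

Call job $l$ *short* if $m_l<3$. A short job has $\pi_l\le\pi_{l-1}/e$ if $l\ge2$, and $\pi_l\le e^{3-\kappa}$ if $l=1$. Let $\pi(S)$ be the sum of the probabilities in a suffix $S$. The short jobs contribute at most
$$(\pi(S)+1)/e+2^\kappa e^{3-\kappa}\le\pi(S)/2+1.\tag{8}$$

**Strong jobs.** Call job $l$ *strong* if it is not short and $m_l-q_l>2$. Condition on the earlier variables, and put $u=e^{x_l-M_{l-1}}$. A job that is not short is a record with probability $1-e^{-u}$. It is strong with probability $1-e^{-u/e^2}\ge e^{-2}(1-e^{-u})$.

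Fix a suffix with $\pi(S)\ge y$. Let $R$ count its records that are not short, and let $F$ count its strong jobs. For a small absolute $\gamma_0>0$, conditioning job by job gives $\mathbb Ee^{2\gamma_0R-2F}\le1$. By Cauchy–Schwarz, independence of the records, and (8),
$$\mathbb Ee^{-F}\le\big(\mathbb Ee^{-2\gamma_0R}\big)^{1/2}\le e^{-\eta(y-2)}$$
for an absolute $\eta\in(0,1)$.

Set $C_0=4/\eta$. Among the suffixes with $\lfloor\pi(S)\rfloor=y$, let $R_y$ count all records of the longest one, and let $F_y$ count the strong jobs of the shortest one. Independence gives $\mathbb Ee^{R_y/C_0}\le e^{\eta(y+1)/2}$. By Cauchy–Schwarz,
$$\mathbb E\exp\frac{R_y-C_0F_y}{2C_0}=\mathcal O(e^{-\eta y/4}).$$
Summing over $y$, the variable $Z^\circ=\max_y(R_y-C_0F_y)$ satisfies $\mathbb Ee^{Z^\circ/(2C_0)}=\mathcal O(1)$.

**Wild blocks.** We have $\mathbb Ee^{|G_l|/2}\le\mathbb Ee^{G_l/2}+\mathbb Ee^{-G_l/2}=\frac32\sqrt\pi<e$. So a block is wild with probability at most $e^{\kappa+1-7\kappa/2}\le e^{-2\kappa}$. The number $Y$ of jobs in wild blocks therefore satisfies $\mathbb Ee^Y\le(1+e^{-\kappa})^{2^\kappa}\le e$.

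In the other blocks, every promoted job is a record. Every strong job is promoted with at least $m_l-\max\{q_l,1\}-1\ge1$ units left, so it is solid. Thus $Z\le Z^\circ+(1+C_0)Y$. Cauchy–Schwarz with $\gamma=1/(4C_0)$ finishes the proof. ∎

### A.2 The Error Variables

By Lemma 2.3(a), a job that is not solid in stage $h$ has $2^{h-1}\le p_j\le28\kappa_j2^h$. This leaves at most $\kappa_j$ *critical* stages for $j$, determined by the instance. Their ranks are within a factor $2^{\kappa_j}$ of $p_j/w_j$.

**The variables $\xi_j$.** For a critical stage $h$, let $\delta2^{h-1}$ be the distance from $p_j$ to the last grid point of stage $h-1$ below it. Then $\delta$ is uniform in $(0,1]$. Let $\xi_j$ be the maximum of $(\log(1/\delta)-2\kappa_j)^+$ over the critical stages.

Promotions happen only at grid points, so (5) holds. The $\xi_j$ are independent, and $\Pr[\xi_j>x]\le2^{-\kappa_j-x}$. Hence
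$$\mathbb E\,2^{\sum_j\xi_j/2}\le\prod_j(1+2^{-\kappa_j})=\mathcal O(1).\tag{9}$$

**The variables $U_{g,h}$.** The *undisturbed process* of $g$ consists of the quanta that its jobs released before $t$ would get if $g$ never retired. By Lemma 2.1(c), it depends only on the instance and on the random numbers of $g$. It does not depend on when the quanta are executed.

Consider the sequence of jobs that enter stage $h-1$ in this process. Lemma A.1 assigns a variable $Z$ to each of its prefixes. Let $\mu_g=1+|O\cap g|$.

- Let $Z_h$ be the maximum over the whole sequence and, for each $o\in O\cap g$, the prefix of jobs older than $o$.
- Let $\tilde Z_h$ be the maximum over the prefixes that omit at most $\kappa_g$ jobs.

Set
$$U_{g,h}=\max\{0,\ Z_h-\gamma^{-1}\ln\mu_g,\ \tilde Z_h-\gamma^{-1}\ln(\kappa_g+1)\}.$$
Conditioned on the lower stages, $\mathbb Ee^{\gamma U_{g,h}}=\mathcal O(1)$. If $U_{g,h}>0$, then $h$ is critical for some job of $g$.

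**The variables $X_g$.** For any job $j$ and any integer $k\ge\kappa_j$, sum $U_{g,h}$ over the stages whose rank is within a factor $2^k$ of $p_j/w_j$, and subtract $C_1k$. Let $X'_g$ be the positive part of the maximum over all pairs $(j,k)$. At most $2^k$ jobs have $\kappa_j\le k$. So for a large absolute $C_1$, conditioning stage by stage gives
$$\mathbb Ee^{\gamma X'_g}\le1+\sum_{k\ge1}2^ke^{\mathcal O(k)-\gamma C_1k}\le2.$$
The $X'_g$ are independent.

If $g$ ever retires, apply Lemma A.1 to its new blocks. Let $Z''_g$ be the maximum over all stages and prefixes. Only $\kappa_g^2$ critical stages matter, each with at most $\kappa_g$ prefixes. Put $X''_g=(Z''_g-3\gamma^{-1}\ln\kappa_g)^+$, or $X''_g=0$ if $g$ never retires.

Reveal the grids in advance, and the new Gumbel variables of $g$ at its retirement. This determines $X''_g$. Conditioned on everything revealed earlier, $\mathbb Ee^{\gamma X''_g}=\mathcal O(1)$. Finally, let $X_g=X'_g+X''_g$.

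### A.3 Proof of Theorem 3.1(i)

Let $I$ be an interval of $\ell$ integers. No job is parked for two values of $c$ at once, so
$$\sum_{i\in I}\sum_{c\le i}b^{c-i}N_c\le S_I:=2\sum_j\xi_j+\sum_g\alpha_gX_g,\qquad \alpha_g=\sum_{i\in I}\ \sum_{c\le i:\,w_g\kappa_g\le b^c}\frac{w_g}{b^i}.$$
We have $\alpha_g\le4/\kappa_g\le1$, and $\sum_g\alpha_g\le\ell$ by (1).

Jensen's inequality and independence give $\mathbb E\exp(\gamma\sum_g\alpha_gX'_g)\le2^\ell$. Conditioning in the order of retirement likewise gives $\mathbb E\exp(\gamma\sum_g\alpha_gX''_g)\le e^{\mathcal O(\ell)}$. With (9) and Hölder's inequality, $\mathbb Ee^{\gamma'S_I}\le e^{\mathcal O(\ell)}$ for an absolute $\gamma'>0$.

If more than a quarter of $I$ is bad, then $S_I>\nu\ell/4$. For $\nu$ large enough in terms of $b$, the latter event has probability at most $(4b)^{-\ell}$.

Now suppose that none of $a$ given consecutive integers is fine. The largest is the top of an interval of which more than a quarter is bad. Continue directly below this interval, and repeat until all $a$ integers are covered. The union is an interval with a fixed top and length $\ell\ge a$, of which more than a quarter is bad. Summing over $\ell$ gives the bound $2(4b)^{-a}$.

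Finally, $S_I$ depends on $t$ only through $O(t)$ and the set of released jobs. This pair takes at most $2n$ values, and a union bound gives the second claim. ∎

## B Counting: Missing Proofs of Section 3.3

*Proof of Lemma 3.8.* Lemma 3.4(b) covers the old jobs. Consider a light queue $(g,h)$ of rank $\theta\ge\theta^*$. Let $v$ be the total remaining time of the jobs of $g\setminus O$ that are new for $\theta$. Let $u$ be the number of jobs of $O$ in the queue. We bound the number of new jobs in the queue by $\mathcal O(v/2^h+u)$ plus an *excess*.

**Case (1): The queue is not irregular.** All its new jobs are fresh and solid, so the excess is 0.

**Case (2): It is irregular, and $g$ has not retired.** Set aside the started job, if there is one. If new jobs remain, let $j_0$ be the oldest. List the jobs from $j_0$ onwards that enter stage $h$ in the undisturbed process. Stop before the first job of $O$ that is not in the queue.

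This list contains all remaining new jobs of the queue. Its members are new, and none has started stage $h$. So each solid member is counted by $u$ or contributes at least $2^{h-1}$ to $v$. Jobs that begin in stage $h$ are solid, and the promoted ones are controlled by $Z_h$. The excess is at most $1+Z_h$.

**Case (3): It is irregular, and $g$ has retired.** Let $h_0$ be the lowest occupied stage of $g$ at time $t$. No jobs join a retired group. So by Lemma 2.1(c), all quanta started since retirement belong to stages at most $h_0$. Set aside the started job of the queue and the at most one job that entered it through a shortened quantum.

First suppose $2^h\ge256\kappa_g2^{h_0}$. All other jobs entered the queue before retirement, and we use the list from Case (2). Consider a member that is solid in the undisturbed process. If it has started no quantum since retirement, it has received no more than its undisturbed processing before stage $h$. Otherwise, it has received at most $54\kappa_g2^{h_0}\le2^{h-2}$ in total. Either way, its remaining time is at least $2^{h-2}$. The excess is at most $2+Z_h$.

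For the other $\mathcal O(\log\kappa_g)$ stages, split the new jobs by whether they entered before or after retirement. At retirement, fewer than $\kappa_g$ jobs had yet to finish stage $h-1$. So the first part has excess at most $\tilde Z_h$. The second part exists only for $h\le h_0+1$, and has excess at most $Z''_g$.

**Summation.** Multiply by $w_g$ and sum over all queues. By Lemmas 3.3(a) and 3.4(a), the terms $v/2^h$ give $\mathcal O(b^i+\Gamma b^{i-1})$. The terms $u$ give $\mathcal O(w(O))=\mathcal O(b^i)$. Up to a constant factor, the excesses give
$$\operatorname{mass}(\mathcal Q)+\sum_{(g,h)\in\mathcal Q}w_g\log\mu_g+\sum_{g:\,w_g\kappa_g\le b^i}w_g(\log^2\kappa_g+X''_g).$$
The terms $w_g\log^2\kappa_g$ sum to $\mathcal O(b^i)$ by (1).

By Observation 3.7 and $\theta^*\ge T_i$, group $g$ has at most $D_i+2+2\log(b^i/w_g)$ irregular queues. Also, $\log\mu_g\le|O\cap g|$ and $\mu_g\le2b^i/w_g$. So by (1), the middle sum is at most
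$$3D_i\,w(O)+2\sum_{g:\,w_g\kappa_g\le b^i}w_g\log^2(2b^i/w_g)=\mathcal O(b^i).\qquad∎$$

*Proof of Lemma 3.9.* Let $\ell_g$ be the number of stages from the lowest to the highest queue of $g$ in the window.

We first bound these spans. Suppose $g$ has at least two queues in the window, and the highest has rank $\theta$. One of its jobs has run at rank $\theta$ or $\theta/2$. Both ranks are light for $g$ at time $t$, and hence were light earlier. So for $\theta'\le\theta/4$, every job that is new for $\theta'$ is younger than this job. Consequently, no group with a smaller block length has an irregular queue of rank at most $\theta/4$.

Thus the spans of the groups of one weight $w$ become disjoint after removing the top two ranks of each. There are at most $\log(V/w)$ such groups, so their spans sum to $\mathcal O(k+\log(V/w))$. Summing over $w\le V/k$ gives
$$\sum_gw_g\ell_g=\mathcal O(V).\tag{10}$$

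It remains to bound the terms $w_gU_{g,h}$. Let $\omega$ be the largest job weight of a queue in the window with $U_{g,h}>0$. Let $j^*$ be a job of that group for which this stage is critical. Put $k'=V/\omega\ge\max\{k,\kappa_{j^*}\}$. Only groups with $w_g\le\omega$ matter.

First let $\kappa_g\ge k'$. All ranks of $g$ in the window are within a factor $2^{\mathcal O(k'+\log(V/w_g))}$ of $p_{j^*}/w_{j^*}$. By the definition of $X'_g$, their values $U_{g,h}$ sum to at most $\mathcal O(k'+\log(V/w_g))+X_g$. By (1), these groups contribute $\mathcal O(V)+\sum_gw_gX_g$.

Now let $\kappa_g<k'$. If some $U_{g,h}$ in the window is positive, apply the definition of $X'_g$ with a job of $g$ for which $h$ is critical. This bounds the sum by $\mathcal O(\ell_g+\kappa_g)+X_g$. For these groups, $\sum_gw_g\kappa_g=\mathcal O(\omega k')=\mathcal O(V)$, and (10) completes the proof. ∎

## C Lower Bound

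For completeness, we give a version of the argument of [MPT94] with integer processing times.

**Theorem C.1** ([MPT94]). *On instances with at most $n$ jobs, unit weights, and $p_j\ge1$, every randomized non-clairvoyant algorithm has competitive ratio $\Omega(\log n)$.*

*Proof.* Let $m=16^r$ be maximal with $2m^3\le n$. At time 0, release $m$ jobs with independent processing times, where $\Pr[p_j=x]=2^{-x}$ for $x=1,2,\dots$. Let $P$ be their sum. Starting at $t_0=2m-2m^{3/4}$, release one unit job at each of $m^3$ consecutive integer times.

Fix a deterministic algorithm. Throughout this stream, its unfinished work is at least $P-t_0$, which has expectation $2m^{3/4}$. Given its observations, every alive job has expected remaining time at most 2. So it has at least $m^{3/4}$ alive jobs in expectation, and its expected cost is at least $m^{15/4}$.

By Chebyshev's inequality, with probability $1-\mathcal O(m^{-1/2})$ we have $P\le2m+m^{3/4}$, and at least $m^{3/4}/2$ jobs are longer than $r$. For large $r$, an offline schedule can then postpone $\lceil3m^{3/4}/r\rceil$ long jobs, finish the other initial jobs by $t_0$, and serve each unit job on arrival. In every outcome, giving priority to the unit jobs costs $\mathcal O(m^4+mP)$. Hence $\mathbb E[\mathrm{OPT}]=\mathcal O(m^{15/4}/r)$, and Yao's principle gives the ratio $\Omega(r)=\Omega(\log n)$. ∎
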